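\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Speh}{\mathrm{Speh}}
\newcommand{\LJ}{\mathrm{LJ}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\bs}{\backslash}
\newcommand{\one}{\mathbf 1}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{construction}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{subsection}

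\title[Equiangular Lines from Division Algebras]{Equiangular Lines from Division Algebras over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we show that the error term in the problem of equiangular lines with a fixed angle can exceed the square root of the dimension. Let $N_\alpha(d)$ be the largest number of lines in $\R^d$ with common angle $\arccos\alpha$. For angles of infinite spectral radius order it is known that $N_\alpha(d)=d+o(d)$, and the best lower bound in the literature is $d+\Omega(\log\log d)$.

Our first main result gives, for every $\varepsilon>0$, infinitely many such angles with $N_\alpha(d)\geq d+d^{5/8-\varepsilon}$ for all large $d$. The second gives connected regular graphs of fixed degree on $n$ vertices whose second eigenvalue is a \emph{fixed} number and has multiplicity at least $n^{5/8-\varepsilon}$.

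The graphs are built from quotients of the Bruhat--Tits tree of $\GL_2$ over a local division algebra. These quotients fail to be Ramanujan at just one pair of eigenvalues, which comes from Speh representations and does not move with the level.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and Motivation}
A set of lines through the origin of $\R^d$ is \emph{equiangular} if any two of them meet at the same angle. For $\alpha\in(0,1)$, let $N_\alpha(d)$ be the largest size of such a set with angle $\arccos\alpha$. The problem of finding $N_\alpha(d)$ for fixed $\alpha$ and large $d$ goes back to Lemmens--Seidel \cite{LS73}.

The answer is governed by spectral graph theory. Put
\[
\lambda=\frac{1-\alpha}{2\alpha}.
\]
The \emph{spectral radius order} $\kappa(\lambda)$ is the least number of vertices of a graph with largest eigenvalue $\lambda$, or $\infty$ if there is no such graph. After work of Balla--Dr\"axler--Keevash--Sudakov \cite{BDKS18} and Jiang--Polyanskii \cite{JP20}, it was proved by Jiang--Tidor--Yao--Zhang--Zhao \cite[Theorem 1.2]{JTYZZ21} that, for large $d$,
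\begin{equation}\label{eq:JTYZZ}
N_\alpha(d)=
\begin{cases}
\lfloor \kappa(d-1)/(\kappa-1)\rfloor & \text{if }\kappa=\kappa(\lambda)<\infty,\\
d+o(d) & \text{if }\kappa(\lambda)=\infty.
\end{cases}
\end{equation}
What remains is the size of $N_\alpha(d)-d$ in the second case. It is $O(d/\log\log d)$, and it was conjectured in \cite{JP20,JTYZZ21} to be bounded. Schildkraut \cite{Sch23} disproved this by finding infinitely many angles for which it reaches $\Omega(\log\log d)$. To our knowledge, no larger lower bound has appeared; see \cite[\S8]{DLY26} for a recent account. In particular, this leaves open whether the error term can be a power of $d$.

Behind the error term is a question about connected graphs of bounded degree on $n$ vertices: how large can the multiplicity of the second eigenvalue be? Upper bounds are given in \cite{JTYZZ21,BB24}. When the eigenvalue may vary with the graph, Haiman--Schildkraut--Zhang--Zhao \cite{HSZZ22} reach $\sqrt{n/\log_2 n}$. They ask for examples above $\sqrt n$, which is a barrier for methods that use one irreducible representation of a group of symmetries. For equiangular lines, however, the eigenvalue has to be the same for all graphs in the family. This is \cite[Question 6.4]{JTYZZ21}, where the lower bound is again Schildkraut's $\Omega(\log\log n)$.

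\subsection{Our Contribution}
We pass the square root in both problems. For an integer $m\geq2$, put
\begin{equation}\label{eq:beta}
\beta_m:=\frac{5m^2-3m-2}{8m^2}=\frac58-\frac{3m+2}{8m^2}.
\end{equation}

\begin{thm}\label{thm:lines}
Let $m\geq2$ be even, let $\ell$ be a sufficiently large multiple of $3\cdot2^{m/2}$, and let $\alpha=1/(2\sqrt2\,\ell-1)$. Then $\lambda=\ell\sqrt2-1$ has infinite spectral radius order, and there is $c>0$ such that
\[
d+c\,d^{\beta_m}\leq N_\alpha(d)\leq d+o(d)
\]
for all sufficiently large $d$.
\end{thm}

The upper bound is \eqref{eq:JTYZZ}; the lower bound is the new part. Already $\beta_4=33/64$ is larger than $1/2$, and $\beta_m\to5/8$.

\begin{thm}\label{thm:graphs}
Let $m\geq 2$, and assume that one of the following holds:
\begin{enumerate}
\item $m$ is odd and $\lambda$ is a sufficiently large integer;
\item $m$ is even and $\lambda=\ell\sqrt2-1$, with $\ell$ as in Theorem \ref{thm:lines}.
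\end{enumerate}
Then there are $k$ and $c>0$ such that, for infinitely many $n$, some connected $k$-regular graph on $n$ vertices has second eigenvalue exactly $\lambda$, with multiplicity at least $c\,n^{\beta_m}$.
\end{thm}

\subsubsection{Method}
We start from arithmetic quotients of the $(2^m+1)$-regular tree of $\GL_2(\Delta)$, where $\Delta$ is a local division algebra of degree $m$. First \cite{Fir16} used such trees, and the buildings of higher rank, to construct Ramanujan quotients. We are interested in the quotients that are not Ramanujan. As Lubotzky--Samuels--Vishne \cite{LSV05} observed for split local groups, the failure is caused by the residual spectrum of the general linear group.

The main observation is that on this tree the failure is rigid. Only one pair $\pm\theta$ of nontrivial eigenvalues can occur outside the Ramanujan interval, whatever the level. Moreover, a large family of cusp forms on $\GL_m$ all produce the same eigenvalue $\theta$. At a level of norm $q$, the graph has about $q^{4m^2}$ vertices. There are about $q^{m^2/2}$ of these cusp forms, and each gives about $q^{2m^2}$ eigenvectors. Thus
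\[
\frac58=\frac12+\frac18,
\]
where $\frac12$ is the contribution of symmetry and $\frac18$ is that of the coincidence.

This is not yet enough for equiangular lines, since $\kappa(\theta)$ is finite. We therefore use a place where the group is anisotropic modulo its center. An automorphic representation that is a character at such a place is either tempered or one-dimensional. This is the criterion used for unitary groups by Dalal--M\'inguez--Zou \cite[Theorem 3.3.1(2)]{DMZ26}, in the tradition of \cite{LSV05}; we prove the form we need in Proposition \ref{prop:local}(1). It shows that our graphs are covers of \emph{bounded} degree of Ramanujan graphs. Turning the fibers into cliques then lowers the exceptional eigenvalue by $1$. As in \cite{Sch23}, the resulting number is smaller in absolute value than its Galois conjugate, so it is not a spectral radius.

\subsubsection{Limitations}
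We do not determine the true order of $N_\alpha(d)-d$, and we do not know whether $5/8$ can be improved. Theorem \ref{thm:lines} concerns special angles. Some restriction is unavoidable, since $N_\alpha(d)\leq d+2$ unless $\lambda$ is a totally real algebraic integer \cite[Proposition 23]{JP20}.

\subsubsection{Conditionality}
All results are unconditional. The deep inputs are the theorems of L.~Lafforgue, M\oe glin--Waldspurger and Badulescu--Roche collected in Theorem \ref{thm:global}, and Friedman's theorem on random regular graphs.

\subsection{Notation}
\subsubsection{Conventions}
Graphs are simple. For a finite graph $G$, we write $|G|$ for its number of vertices, $A_G$ for its adjacency matrix, and $\mult_G(\mu)$ for the multiplicity of $\mu$ as an eigenvalue of $A_G$. The all-ones vector and matrix are $\one$ and $J$.

Throughout, $F=\F_2(T)$, with ring of ad\`eles $\A$. Its three places of degree one are $\infty$, $0$ and $1$, and every place other than $\infty$ is called finite. For a central simple $F$-algebra $D$, we put $D_v=D\otimes_FF_v$. We write $D_\A^\times$ and $D_f^\times$ for the groups of ad\`elic and finite ad\`elic points of $D^\times$, and $\Nrd$ for the reduced norm.

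Representations of local groups are smooth and complex. The symbol $\times$ between representations denotes normalized parabolic induction. A character of the multiplicative group of a local field is viewed as a character of any inner form of $\GL_n$ through $\Nrd$, and $\nu$ is the normalized absolute value.

\subsubsection{Notation Reference}
The following symbols keep their meaning in all sections:
\begin{itemize}
\item $m\geq2$ is a fixed integer, $Q=2^m$, and
\[
\theta=\sqrt Q\,(2^{1/2}+2^{-1/2})=3\cdot2^{(m-1)/2}.
\]
Note that $2\sqrt Q<\theta<Q+1$.
\item $\Delta$ is the central division algebra over $F_\infty$ of invariant $1/m$.
\item $D$ is the division algebra, and $R$ the finite group, of \S\ref{ssec:algebra}.
\item $P$ is a finite place of degree at least $2$, and $q=2^{\deg P}$.
\item $Y_P$ is the graph of Definition \ref{def:Y}, and $X_P$ is the component chosen in Theorem \ref{thm:X}.
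\end{itemize}
In Part 1, the letters $c,C$ denote positive constants that do not depend on $P$.

\part{An Exceptional Eigenvalue}

\section{Background Material}
This section states the results from representation theory that we use.

\subsection{The Tree}\label{ssec:tree}
Let $\mc O_\Delta$ be the maximal order of $\Delta$ and $\Pi$ a uniformizer. The residue field has $Q$ elements, and $\nu(\Pi)=1/2$. The Bruhat--Tits tree $\mc T$ of $\GL_2(\Delta)$ is $(Q+1)$-regular. Its vertex set is $\GL_2(\Delta)/K_\infty$, where
\[
K_\infty:=\GL_2(\mc O_\Delta)\cdot\mathrm{diag}(\Pi,\Pi)^\Z.
\]
Its adjacency operator is the Hecke operator of $K_\infty\,\mathrm{diag}(\Pi,1)\,K_\infty$.

Let $\pi$ be an irreducible representation of $\GL_2(\Delta)$ with $\pi^{K_\infty}\neq0$. By the theory of spherical functions \cite{Car79}, the space $\pi^{K_\infty}$ is a line, and $\pi$ is a subquotient of $\chi\times\chi^{-1}$ for an unramified character $\chi$ of $\Delta^\times$. The adjacency operator acts on this line by
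\begin{equation}\label{eq:satake}
\mu(\pi):=\sqrt Q\,(z+z^{-1}),\qquad z=\chi(\Pi).
\end{equation}
This number is real when $\pi$ is unitary. Conversely, every such $\chi\times\chi^{-1}$ has a nonzero $K_\infty$-fixed vector.

\subsection{Local Representations}
Let $L$ be a completion of $F$, and let $\St_a$ be the unitary Steinberg representation of $\GL_a(L)$.

\subsubsection{Speh Representations}
For an irreducible tempered representation $\tau$ of $\GL_a(L)$ and $b\geq1$, let $\Speh(\tau,b)$ be the unique irreducible quotient of
\[
\nu^{(b-1)/2}\tau\times\nu^{(b-3)/2}\tau\times\dots\times\nu^{-(b-1)/2}\tau.
\]
It is unitary. We use the following parts of the Bernstein--Zelevinsky classification \cite{Zel80}.
\begin{itemize}
\item In the Grothendieck group, an irreducible representation $u$ is an integer combination of products of essentially square-integrable representations, each product having the same cuspidal support as $u$.
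\item An irreducible tempered representation is a product of unitary square-integrable ones. If its cuspidal support consists of characters, then the factors have the form $\eta\,\St_a$ with $\eta$ a unitary character.
\item If $\sigma$ is unitary supercuspidal, then in the Grothendieck group
\begin{align}
\nu^{1/2}\sigma\times\nu^{-1/2}\sigma&=\Speh(\sigma,2)+\delta(\sigma),\label{eq:Zcusp}\\
\nu^{1/2}\St_m\times\nu^{-1/2}\St_m&=\Speh(\St_m,2)+\St_{m+1}\times\St_{m-1},\label{eq:ZSt}
\end{align}
where $\delta(\sigma)$ is irreducible and square-integrable.
\item If $\chi_1,\dots,\chi_m$ are unitary characters, then
\begin{equation}\label{eq:Zps}
\Speh(\chi_1\times\dots\times\chi_m,2)=(\chi_1\circ\det\nolimits_{\GL_2})\times\dots\times(\chi_m\circ\det\nolimits_{\GL_2}).
\end{equation}
\end{itemize}

\subsubsection{Transfer to Inner Forms}

\begin{thm}[{\cite{Bad02,Bad07,BHLS10}}]\label{thm:local}
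Let $\Delta'$ be a central division algebra of degree $e$ over $L$. There are homomorphisms $\LJ$ from the Grothendieck group of $\GL_{re}(L)$ to that of $\GL_r(\Delta')$, determined by the equality of characters on matching regular elements up to the sign $(-1)^{re-r}$. They commute with twisting by characters, and satisfy:
\begin{enumerate}
\item $\LJ$ is a bijection on irreducible essentially square-integrable representations. It takes $\St_{re}$ to the Steinberg representation, which for $r=1$ is the trivial character.
\item If $u_i$ is a representation of $\GL_{n_i}(L)$, then $\LJ(u_1\times\dots\times u_k)$ equals $\LJ(u_1)\times\dots\times\LJ(u_k)$ when $e$ divides every $n_i$, and is zero otherwise.
\item If $u$ is irreducible and unitary and $\LJ(u)\neq0$, then $\LJ(u)$ is, up to sign, an irreducible unitary representation, denoted $|\LJ|(u)$.
\end{enumerate}
\end{thm}

We also recall from \cite{Tad90,BHLS10} when a product $\chi_1\times\chi_2$ of two characters of $\Delta'^\times$ has an essentially square-integrable subquotient. This happens only if $\{\chi_1,\chi_2\}=\{\chi\nu^{e/2},\chi\nu^{-e/2}\}$ for some $\chi$, and the subquotient is then the twist of the Steinberg representation by $\chi$. It has no nonzero vector fixed by $\GL_2(\mc O_{\Delta'})$.

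\subsubsection{Depth Zero}\label{sssec:depthzero}
Let $\mathfrak f$ be the residue field of $L$, and inflate representations of $\GL_m(\mathfrak f)$ to $\GL_m(\mc O_L)$. For a character $\varphi=(\varphi_1,\dots,\varphi_m)$ of $(\mathfrak f^\times)^m$, let $I(\varphi)$ be the corresponding principal series of $\GL_m(\mathfrak f)$. Call $\varphi$ \emph{regular} if the $\varphi_i$ are distinct. In that case $I(\varphi)$ is irreducible, and it determines $\varphi$ up to order. We need two standard facts \cite{Mor99}.
\begin{itemize}
\item Let $W$ be an irreducible cuspidal representation of $\GL_m(\mathfrak f)$. The irreducible representations of $\GL_m(L)$ containing $W$ are the unramified twists of one unitary supercuspidal representation.
\item Let $\varphi$ be regular. An irreducible representation of $\GL_m(L)$ containing $I(\varphi)$ is of the form $\chi_1\times\dots\times\chi_m$, where $\chi_i$ restricts to $\varphi_i$ on $\mc O_L^\times$. Its vectors fixed by the kernel of $\GL_m(\mc O_L)\to\GL_m(\mathfrak f)$ form one copy of $I(\varphi)$.
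\end{itemize}

\subsection{Automorphic Representations}
The next statement combines the Jacquet--Langlands correspondence of Badulescu--Roche \cite[\S3]{BR17}, the description of the discrete spectrum of $\GL_n$ by M\oe glin--Waldspurger \cite{MW89}, and the Ramanujan conjecture proved by Lafforgue \cite[Th\'eor\`eme VI.10]{Laf02}.

\begin{thm}\label{thm:global}
Every local component of a unitary cuspidal automorphic representation of $\GL_a(\A)$ is tempered.

Let $\mc D$ be a central division algebra of degree $n$ over $F$. The irreducible automorphic representations $\pi$ of $\mc D_\A^\times$ with unitary central character occur with multiplicity one. They are in bijection with the pairs $(\tau,b)$ such that
\begin{itemize}
\item $b$ divides $n$, and $\tau$ is a unitary cuspidal automorphic representation of $\GL_{n/b}(\A)$;
\item at every place $v$, the transfer $\LJ(\Speh(\tau_v,b))$ to $\mc D_v^\times$ is nonzero.
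\end{itemize}
Under this bijection, $\pi_v=|\LJ|(\Speh(\tau_v,b))$ for all $v$.
\end{thm}

We call $(\tau,b)$ the \emph{parameter} of $\pi$. If $b=n$, then $\tau$ is a character of $\A^\times/F^\times$ and $\pi=\tau\circ\Nrd$.

\section{Speh Representations at the Ramified Places}

\subsection{Cuspidal Supports}

\begin{lem}\label{lem:support}
In the setting of Theorem \ref{thm:local}, let $r\in\{1,2\}$. Let $u$ be an irreducible unitary representation of $\GL_{re}(L)$ with $\LJ(u)\neq0$. Assume that $\pi=|\LJ|(u)$ is a subquotient of a product $\chi_1\times\dots\times\chi_r$ of characters of $\Delta'^\times$. Then $u$ has the same cuspidal support as $\chi_1\St_e\times\dots\times\chi_r\St_e$.
\end{lem}

\begin{proof}
Write $u$ as an integer combination of products of essentially square-integrable representations, and apply $\LJ$. We find a product $\delta_1\times\dots\times\delta_k$ with the cuspidal support of $u$ such that $\pi$ is a subquotient of $\LJ(\delta_1)\times\dots\times\LJ(\delta_k)$. In particular $k\leq r$.

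If $k=r$, uniqueness of the cuspidal support of $\pi$ gives $\LJ(\delta_i)=\chi_i$ after reordering. Hence $\delta_i=\chi_i\St_e$.

Otherwise $k=1$ and $r=2$, so $\pi=\LJ(\delta_1)$ is essentially square-integrable. Then $\{\chi_1,\chi_2\}=\{\chi\nu^{\pm e/2}\}$ and $\delta_1=\chi\St_{2e}$ for some $\chi$. This has the cuspidal support of $\chi\nu^{e/2}\St_e\times\chi\nu^{-e/2}\St_e$.
\end{proof}

To compare cuspidal supports, we record a character of absolute value $\nu^s$ as the monomial $x^{2s}$, and a multiset of characters as the sum of these monomials. For $a\in\Z$ put
\[
[a]:=\frac{x^a-x^{-a}}{x-x^{-1}}.
\]
The $[a]$ with $a\geq1$ are linearly independent, while $[0]=0$ and $[-a]=-[a]$. For $a,b\geq1$ and $i\in\Z$ we have
\begin{equation}\label{eq:CG}
[a][b]=\sum_{j=1}^{\min(a,b)}[a+b+1-2j],\qquad (x^i+x^{-i})[a]=[a+i]+[a-i].
\end{equation}
If $\tau=\eta_1\St_{a_1}\times\dots\times\eta_k\St_{a_k}$ with the $\eta_i$ unitary, then the cuspidal support of $\Speh(\tau,b)$ is recorded by
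\begin{equation}\label{eq:record}
[b]\,([a_1]+\dots+[a_k]).
\end{equation}
By \eqref{eq:CG}, this is a sum of exactly $\sum_i\min(a_i,b)$ terms $[j]$ with $j\geq1$.

\subsection{The Possible Local Components}

\begin{prop}\label{prop:local}
Let $ab=2m$, let $\tau$ be an irreducible tempered representation of $\GL_a(L)$, and let $u=\Speh(\tau,b)$.
\begin{enumerate}
\item Suppose that $u$ transfers to a character $\chi\circ\Nrd$ of a division algebra of degree $2m$. Then $b=1$ or $b=2m$.
\item Suppose that $L=F_\infty$, that $b<2m$, and that $u$ transfers to a representation $\pi$ of $\GL_2(\Delta)$ with $\pi^{K_\infty}\neq0$. Then $|\mu(\pi)|\leq2\sqrt Q$ or $\mu(\pi)=\pm\theta$. If $b=1$, the first alternative holds.
\end{enumerate}
\end{prop}

\begin{proof}
In both situations, Lemma \ref{lem:support} shows that the cuspidal support of $u$, and hence that of $\tau$, consists of characters. So $\tau=\eta_1\St_{a_1}\times\dots\times\eta_k\St_{a_k}$ with the $\eta_i$ unitary, and \eqref{eq:record} applies.

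\noindent\underline{Statement (1)}

By Lemma \ref{lem:support}, the polynomial \eqref{eq:record} equals $x^{2s}[2m]$, where $|\chi|=\nu^s$. Symmetry under $x\mapsto x^{-1}$ gives $s=0$. Thus $\sum_i\min(a_i,b)=1$. This means that $k=1$ and $\min(a,b)=1$.

\noindent\underline{Statement (2)}

Realize $\pi$ as a subquotient of $\chi\times\chi^{-1}$, with $\chi$ unramified and $|\chi|=\nu^s$, $s\geq0$. By Lemma \ref{lem:support}, the polynomial \eqref{eq:record} equals $(x^{2s}+x^{-2s})[m]$. Comparing top exponents shows that $2s\in\Z$, so
\[
[b]\,([a_1]+\dots+[a_k])=[m+2s]+[m-2s].
\]
By linear independence, $2s\leq m$ and $\sum_i\min(a_i,b)\leq2$. In particular $k\leq2$.

\noindent\underline{Case 1: $b=1$.}
Here $u=\tau$, and $\LJ(u)\neq0$ forces $m$ to divide each $a_i$. If $k=1$, then $\pi$ is a twist of the Steinberg representation, contradicting $\pi^{K_\infty}\neq0$. So $a_1=a_2=m$. The left side is $2[m]$, and $s=0$.

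\noindent\underline{Case 2: $1<b<2m$ and $k=2$.}
Then $a_1=a_2=1$. The left side is $2[b]$, and again $s=0$.

\noindent\underline{Case 3: $1<b<2m$ and $k=1$.}
Then $a_1=a\geq2$, so $\min(a,b)=2$. The left side is $[a+b-1]+[a+b-3]$, and $s=1/2$.

Now apply \eqref{eq:satake}, where $|z|=2^{-s}$. If $s=0$, then $|\mu(\pi)|\leq2\sqrt Q$. If $s=1/2$, then $z$ is real because $z+z^{-1}$ is real and $|z|\neq1$. Hence $z=\pm2^{-1/2}$ and $\mu(\pi)=\pm\theta$.
\end{proof}

The value $\theta$ does occur, and Speh representations of length two are compatible with anisotropic places:

\begin{lem}\label{lem:exist}
The following hold:
\begin{enumerate}
\item $\Speh(\St_m,2)$ transfers to a representation $\pi$ of $\GL_2(\Delta)$ with $\pi^{K_\infty}\neq0$ and $\mu(\pi)=\theta$.
\item If $\sigma$ is a unitary supercuspidal representation of $\GL_m(L)$, then $\Speh(\sigma,2)$ has nonzero transfer to every central division algebra of degree $2m$ over $L$.
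\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply $\LJ$ to \eqref{eq:ZSt}. Since $m\geq2$ does not divide $m-1$, the last term goes to zero. Hence $\LJ(\Speh(\St_m,2))=\nu^{1/2}\times\nu^{-1/2}$. This is irreducible by Theorem \ref{thm:local}(3), and \eqref{eq:satake} applies with $z=2^{-1/2}$.

For (2), apply $\LJ$ to \eqref{eq:Zcusp}. The left side goes to zero, so $\LJ(\Speh(\sigma,2))=-\LJ(\delta(\sigma))\neq0$.
\end{proof}

\section{Construction of the Arithmetic Graphs}

\subsection{The Algebra and the Level}\label{ssec:algebra}
Let $D$ be the central division algebra of degree $2m$ over $F$ with
\[
\inv_\infty D=\frac1m,\qquad \inv_0D=\inv_1D=-\frac1{2m},
\]
and split at all other places. It exists because the invariants sum to zero. Then $D_\infty^\times\cong\GL_2(\Delta)$, while $D_0$ and $D_1$ are division algebras. Fix a maximal $\F_2[T]$-order of $D$, with completions $\mc O_{D,v}$.

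For $v\in\{0,1\}$, fix a unitary supercuspidal representation $\sigma_v$ of $\GL_m(F_v)$ that contains a cuspidal representation of $\GL_m(\F_2)$. By Lemma \ref{lem:exist}(2), we may define
\[
\xi_v:=|\LJ|(\Speh(\sigma_v,2)),\qquad K_v:=\mc O_{D,v}^\times\cap\ker\xi_v.
\]
Since $\xi_v$ is finite-dimensional, $K_v$ is a compact open normal subgroup of $D_v^\times$. Let $D_0^1\subseteq\mc O_{D,0}^\times$ be the group of elements of reduced norm one, and put
\[
R:=D_0^1/(D_0^1\cap K_0).
\]
This is a finite group. All of these choices are made once, and depend only on $m$.

Now let $P$ be a finite place of degree at least $2$. Let $K_P$ be the kernel of the reduction map $\mc O_{D,P}^\times\to\GL_{2m}(\F_q)$, and set
\[
K:=K_0\times K_1\times K_P\times\prod_{v\neq\infty,0,1,P}\mc O_{D,v}^\times\subseteq D_f^\times.
\]

\begin{dfn}\label{def:Y}
Let $Y_P:=D^\times\bs\big(D_f^\times/K\times\mc T\big)$, with adjacency induced from $\mc T$.
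\end{dfn}

The vertex set of $Y_P$ is $D^\times\bs D_\A^\times/KK_\infty$. It is finite, because $D^\times\bs D_\A^\times/F_\infty^\times$ is compact. Enlarging $K_P$ to $\mc O_{D,P}^\times$ gives a double coset space that does not depend on $P$, so
\begin{equation}\label{eq:size}
|Y_P|\leq C\,|\GL_{2m}(\F_q)|\leq Cq^{4m^2}.
\end{equation}
The group $R$ acts on $Y_P$ by right translation at the place $0$, preserving adjacency.

\begin{lem}\label{lem:simple}
If $\deg P$ is large, then $Y_P$ is a simple $(Q+1)$-regular graph, and $R$ acts freely on its vertices.
\end{lem}

\begin{proof}
Let $g\in D_f^\times$ and let $y$ be a vertex of $\mc T$. It suffices to show that if $\gamma\in D^\times\cap gD_0^1Kg^{-1}$ moves $y$ by distance at most $2$, then $\gamma=1$. Indeed, this prevents any two among $(gK,y)$ and its neighbors from being identified. It also shows that $(g\rho K,y)$ is identified with $(gK,y)$, for $\rho\in D_0^1$, only if $\rho\in K_0$.

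The reduced norm of such a $\gamma$ is a unit at all finite places, so it equals $1$. Hence $\gamma$ is conjugate in $D_\infty^\times$ to an element of reduced norm one that moves the base vertex by at most $2$. These elements form a compact set, so $|\Nrd(\gamma-1)|_\infty\leq C$. On the other hand, $\Nrd(\gamma-1)$ is integral at all finite places and vanishes at $P$. It is therefore a polynomial of bounded degree divisible by $P$, and so is zero once $\deg P$ is large. As $D$ is a division algebra, $\gamma=1$.
\end{proof}

From now on, $\deg P$ is large enough for Lemma \ref{lem:simple} to hold.

\subsection{Relation to Automorphic Forms}
The space of functions on the vertices decomposes as
\begin{equation}\label{eq:decomp}
\C^{Y_P}=\bigoplus_\pi\ \pi_f^K\otimes\pi_\infty^{K_\infty},
\end{equation}
where $\pi$ runs over the irreducible automorphic representations of $D_\A^\times$ with central character trivial on $F_\infty^\times$. These central characters are unitary, since $\A^\times/F^\times F_\infty^\times$ is compact. On a nonzero summand, $A_{Y_P}$ acts by the scalar $\mu(\pi_\infty)$, and $R$ acts through $\pi_0$.

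\begin{prop}\label{prop:spectrum}
The following hold:
\begin{enumerate}
\item On the $R$-invariant functions, every eigenvalue $\mu$ of $A_{Y_P}$ satisfies $|\mu|\leq2\sqrt Q$ or $\mu=\pm(Q+1)$.
\item On their orthogonal complement, every eigenvalue satisfies $|\mu|\leq2\sqrt Q$ or $\mu=\pm\theta$.
\item $Y_P$ has at most $Cq$ connected components, and $R$ preserves each of them.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\pi$ contribute to \eqref{eq:decomp}, and let $(\tau,b)$ be its parameter. If $b=2m$, then $\pi=\tau\circ\Nrd$. Its summand is $R$-invariant, and its eigenvalue is $\pm(Q+1)$. If $b<2m$, then Proposition \ref{prop:local}(2) applies to $\pi_\infty$. This proves (2).

Suppose that the summand of $\pi$ contains a nonzero $R$-invariant vector. Since $D_0^1$ is normal in $D_0^\times$ and $\pi_0$ is irreducible, $D_0^1$ acts trivially on $\pi_0$. So $\pi_0$ is a character of the form $\chi\circ\Nrd$. By Proposition \ref{prop:local}(1), we have $b=2m$ or $b=1$. In the latter case $|\mu(\pi_\infty)|\leq2\sqrt Q$. This proves (1).

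The indicator functions of the components form a basis of the eigenspace for $Q+1$. They are $R$-invariant by (2). Only representations with $b=2m$ contribute to this eigenspace, so its dimension is at most the index of $F^\times\Nrd(KK_\infty)$ in $\A^\times$. Since $\F_2[T]$ is a principal ideal domain,
\[
\A^\times=F^\times\cdot\Big(F_\infty^\times\times\prod_{v\neq\infty}\mc O_{F_v}^\times\Big).
\]
The index of $\Nrd(KK_\infty)$ in the second factor is a product of local indices. These are $q-1$ at $P$, constants at $\infty$, $0$ and $1$, and one elsewhere. This proves (3).
\end{proof}

\subsection{Counting Cusp Forms}

\begin{dfn}
Let $\mc F_P$ be the set of unitary cuspidal automorphic representations $\tau$ of $\GL_m(\A)$ such that:
\begin{itemize}
\item $\tau_\infty=\St_m$;
\item $\tau_v$ is an unramified twist of $\sigma_v$ for $v\in\{0,1\}$;
\item $\tau_P=\chi_1\times\dots\times\chi_m$ for unitary characters $\chi_i$ that are at most tamely ramified;
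\item $\tau_v$ is unramified at every other place.
\end{itemize}
\end{dfn}

\begin{prop}\label{prop:count}
If $\deg P$ is large, then $|\mc F_P|\geq c\,q^{m(m+1)/2}$.
\end{prop}

\begin{proof}
Let $B$ be the central division algebra of degree $m$ over $F$ with invariants $1/m$ at $\infty$ and $-1/m$ at $0$, and split elsewhere. Fix a maximal order, and put $U=\prod_{v\neq\infty}\mc O_{B,v}^\times$. Let $\mc A$ be the space of smooth functions on the compact space $B^\times\bs B_f^\times$. By Theorem \ref{thm:global}, $\mc A$ is the direct sum of the $\pi'_f$, where $\pi'$ runs once over the automorphic representations of $B_\A^\times$ with $\pi'_\infty$ trivial.

Let $W_0$ be an irreducible constituent of the restriction of $\LJ(\sigma_0)$ to $\mc O_{B,0}^\times$. Let $W_1$ be the cuspidal representation of $\GL_m(\F_2)$ contained in $\sigma_1$. With the notation of \S\ref{sssec:depthzero} at the place $P$, put
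\[
I=\bigoplus_\varphi I(\varphi),\qquad I_{\mathrm{reg}}=\bigoplus_{\varphi\text{ regular}}I(\varphi),\qquad W=W_0\otimes W_1\otimes I_{\mathrm{reg}}.
\]
We view $W$ as a representation of $U$, trivial at the remaining places. The proposition follows from the next two claims.

\noindent\underline{Claim (1): $\dim\Hom_U(W,\mc A)\geq c\,q^{m(m+1)/2}$.}

Let $\Gamma=B^\times\cap U$, which does not depend on $P$. Its elements have reduced norm one, and the norm-one group of $B_\infty$ is compact. So $\Gamma$ is a discrete subgroup of a compact group, hence finite. Its order is odd, since $\gamma^2=1$ implies $\gamma=1$ in a division ring of characteristic $2$. The space $\mc A$ contains the smooth functions on the open subset $\Gamma\bs U$, so Frobenius reciprocity gives
\[
\dim\Hom_U(W,\mc A)\geq\dim W^\Gamma.
\]

The representation $I$ is the permutation representation on the cosets of the upper unitriangular subgroup of $\GL_m(\F_q)$. The stabilizer of a coset in $\mc O_{B,P}^\times$ is a pro-$2$ group, so $\Gamma$ permutes the cosets freely. Thus $I$ is a free $\C[\Gamma]$-module, and so is $W_0\otimes W_1\otimes I$. All the $I(\varphi)$ have the same dimension, and the proportion of non-regular $\varphi$ is at most $\binom m2/(q-1)$. Therefore
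\[
\dim W^\Gamma\geq\dim(W_0\otimes W_1\otimes I)\left(\frac1{|\Gamma|}-\frac{\binom m2}{q-1}\right).
\]
Since $\dim I\geq(q-1)^mq^{m(m-1)/2}$, the claim follows for large $q$.

\noindent\underline{Claim (2): each $\pi'$ that contributes comes from $\mc F_P$ and contributes at most $C$.}

Suppose that $\Hom_U(W,\pi'_f)\neq0$, and let $(\tau,b)$ be the parameter of $\pi'$. By \S\ref{sssec:depthzero}, $\pi'_1$ is an unramified twist of $\sigma_1$. It is supercuspidal, so $b=1$, and $\tau_v=\pi'_v$ for $v\neq\infty,0$.

The tempered representations $\tau_\infty$ and $\tau_0$ have nonzero transfer to a division algebra. They are therefore square-integrable, by Theorem \ref{thm:local}(2). As $\pi'_\infty$ is trivial, $\tau_\infty=\St_m$. At $0$, the space $\Hom_{\mc O_{B,0}^\times}(\LJ(\sigma_0),\pi'_0)$ is a nonzero finite-dimensional representation of $B_0^\times/\mc O_{B,0}^\times\cong\Z$. An eigenvector identifies $\pi'_0$ with an unramified twist of $\LJ(\sigma_0)$. Hence $\tau_0$ is an unramified twist of $\sigma_0$.

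By \S\ref{sssec:depthzero}, $\tau_P$ is a product of $m$ tame characters with distinct restrictions to the units. They are unitary because $\tau_P$ is tempered. At the other places $\tau_v$ is unramified. So $\tau\in\mc F_P$.

Finally, $\dim\Hom_U(W,\pi'_f)$ is a product of local multiplicities. Those at $0$ and $1$ are fixed finite numbers, since an unramified twist does not change the restriction to a compact subgroup. The one at $P$ is $m!$, and the others are equal to one.
\end{proof}

\subsection{The Multiplicity}
We collect everything that Part 2 needs in one statement.

\begin{thm}\label{thm:X}
There are a finite group $R$ and constants $c,C>0$ with the following property. For every finite place $P$ of large degree, there is a connected $(Q+1)$-regular graph $X_P$, with an action of $R$ by automorphisms that is free on vertices, such that:
\begin{enumerate}
\item on the $R$-invariant functions, every eigenvalue other than $\pm(Q+1)$ has absolute value at most $2\sqrt Q$;
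\item on their orthogonal complement, every eigenvalue is at most $\theta$;
\item $|X_P|\leq Cq^{4m^2}$ and $\mult_{X_P}(\theta)\geq c\,q^{4m^2\beta_m}$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\tau\in\mc F_P$. By Lemma \ref{lem:exist} and Theorem \ref{thm:global}, the pair $(\tau,2)$ is the parameter of an automorphic representation $\pi$ of $D_\A^\times$. We compute its summand in \eqref{eq:decomp} place by place.
\begin{itemize}
\item At $\infty$, we have $\pi_\infty^{K_\infty}\neq0$ and $\mu(\pi_\infty)=\theta$.
\item At $v\in\{0,1\}$, the component $\pi_v$ is an unramified twist of $\xi_v$, so $K_v$ acts trivially.
\item At $P$, by \eqref{eq:Zps}, the component $\pi_P$ is induced from a tame character of the parabolic subgroup of type $(2,\dots,2)$. So $\dim\pi_P^{K_P}$ is the number of flags of this type in $\F_q^{2m}$. The open Bruhat cell alone contains $q^{2m^2-2m}$ of them.
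\item At the other places, $\pi_v$ is unramified, again by \eqref{eq:Zps}.
\end{itemize}
Different $\tau$ give different $\pi$. By Proposition \ref{prop:count},
\[
\mult_{Y_P}(\theta)\geq c\,q^{m(m+1)/2}\,q^{2m^2-2m}=c\,q^{(5m^2-3m)/2}.
\]
By Proposition \ref{prop:spectrum}(3), after decreasing $c$, some component $X_P$ satisfies
\[
\mult_{X_P}(\theta)\geq c\,q^{(5m^2-3m)/2-1}=c\,q^{4m^2\beta_m},
\]
and $R$ preserves it. The remaining assertions are inherited from \eqref{eq:size}, Lemma \ref{lem:simple} and Proposition \ref{prop:spectrum}.
\end{proof}

\part{From Graphs to Lines}

The number $\theta$ is the spectral radius of the star with $\theta^2$ leaves, so it falls under the first case of \eqref{eq:JTYZZ}. In \S\ref{sec:shift} we use the action of $R$ to move the eigenvalue. In \S\ref{sec:lines} we turn the resulting graphs into equiangular lines.

\section{Moving the Second Eigenvalue}\label{sec:shift}

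\subsection{The Construction}
Call an integer $t\geq4$ \emph{admissible} if it is even and
\begin{equation}\label{eq:admissible}
t\,(\theta-2\sqrt Q)>|R|,\qquad t\,\theta>3(Q+1)\sqrt t+|R|.
\end{equation}
All large even integers are admissible, and the condition does not involve $P$.

Fix an admissible $t$ and an integer $j\geq0$. By Friedman's theorem \cite{Fri08}, for every large $h$ there is a $t$-regular graph $H$ on $h$ vertices such that $A_H$ has norm at most $2\sqrt{t-1}+1\leq3\sqrt t$ on $\one^\perp$. If $h$ is also even and larger than $j$, there is a $j$-regular graph $H'$ on the same vertex set, for instance a circulant. The two graphs may share edges.

\begin{construction}\label{cons:G}
Let $X=X_P$, and let $S$ be the adjacency matrix of the graph on the vertices of $X$ that makes each $R$-orbit a clique. For large even $h$, let $G=G(P,h)$ be the graph on $h|X|$ vertices with
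\[
A_G=A_X\otimes A_H+S\otimes\mathrm{Id}+\mathrm{Id}\otimes A_{H'}.
\]
\end{construction}

An edge of the first kind changes both coordinates. An edge of the second kind changes only the first coordinate, and an edge of the third kind only the second. So $G$ is simple.

\begin{prop}\label{prop:G}
The graph $G$ is connected and regular of degree
\[
k=t(Q+1)+|R|-1+j.
\]
Its second eigenvalue is $\lambda=t\theta+j-1$, and $\mult_G(\lambda)=\mult_X(\theta)$.
\end{prop}

\begin{proof}
Since $R$ acts freely, $S$ is the sum of the permutation matrices of the nontrivial elements of $R$. It commutes with $A_X$. It acts as $|R|-1$ on the space $V$ of $R$-invariant functions on $X$, and as $-1$ on $V^\perp$. We split the functions on $G$ into three orthogonal subspaces, each stable under $A_G$.
\begin{itemize}
\item On $V\otimes\one$, the matrix acts as $tA_X+|R|-1+j$. Since $X$ is connected, the eigenvalue $k$ occurs once. By Theorem \ref{thm:X}(1), the others are at most $2t\sqrt Q+|R|-1+j$.
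\item On $V^\perp\otimes\one$, it acts as $tA_X-1+j$. By Theorem \ref{thm:X}, its largest eigenvalue here is $\lambda$. The multiplicity is $\mult_X(\theta)$, because $\theta$ does not occur on $V$.
\item On $\C^X\otimes\one^\perp$, its norm is at most $3(Q+1)\sqrt t+|R|-1+j$.
\end{itemize}
By \eqref{eq:admissible}, the bounds in the first and third items are smaller than $\lambda$. Also $\lambda<k$. So the degree $k$ is a simple eigenvalue, which shows that $G$ is connected.
\end{proof}

\subsection{Proof of Theorem \ref{thm:graphs}}\label{ssec:proofgraphs}
If $m$ is odd, then $\theta$ is an integer. Every large integer $\lambda$ is then $t\theta+j-1$ for some admissible $t$ and some $0\leq j<2\theta$.

If $m$ is even, then $\theta=3\cdot2^{m/2-1}\sqrt2$. Take $j=0$ and $t=\ell/(3\cdot2^{m/2-1})$. This $t$ is even, it is admissible for large $\ell$, and $t\theta-1=\ell\sqrt2-1$.

In either case, fix one large even $h$ and let $\deg P\to\infty$. By Theorem \ref{thm:X}(3) and Proposition \ref{prop:G}, the graph $G(P,h)$ has $n\leq hCq^{4m^2}$ vertices, and its second eigenvalue $\lambda$ has multiplicity at least
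\[
c\,q^{4m^2\beta_m}\geq c\,(hC)^{-\beta_m}n^{\beta_m}.
\]
The left side tends to infinity, so $n$ does too. \qed

\section{Equiangular Lines}\label{sec:lines}

\subsection{Gram Matrices}
The passage from graphs to lines is the standard one; see \cite{JTYZZ21,Sch23} and \cite[Lemma 10]{GL26}. We allow some isolated vertices in order to reach every dimension.

\begin{lem}\label{lem:gram}
Let $G$ be a connected $k$-regular graph on $n$ vertices, with second eigenvalue $\lambda>0$ of multiplicity $M$. Let $u\geq0$ be an integer with
\[
(k-\lambda)(2+u/\lambda)\leq n.
\]
Then $N_\alpha(n+u-M)\geq n+u$ for $\alpha=1/(2\lambda+1)$.
\end{lem}

\begin{proof}
Let $A$ be the adjacency matrix of $G$ together with $u$ isolated vertices, and put
\[
\Phi=\lambda\,\mathrm{Id}-A+\tfrac12J.
\]
The matrix $2\alpha\Phi$ has diagonal entries $1$ and off-diagonal entries $\pm\alpha$. We show that it is positive semidefinite with nullity at least $M$. It is then the Gram matrix of $n+u$ unit vectors in $\R^{n+u-M}$, and these span the required lines.

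Let $E$ be the space of vectors that are constant on $G$ and constant on the isolated vertices. Both $E$ and $E^\perp$ are stable under $\Phi$. On $E^\perp$, the matrix $J$ vanishes and all eigenvalues of $A$ are at most $\lambda$. So $\Phi$ is positive semidefinite there, with a kernel of dimension $M$.

Now take the vector in $E$ with value $a$ on $G$ and value $b$ on the isolated vertices, and put $y=na+ub$. The quadratic form of $\Phi$ takes the value
\[
-(k-\lambda)na^2+\lambda ub^2+\tfrac12y^2.
\]
By the Cauchy--Schwarz inequality,
\[
(na)^2=(y-ub)^2\leq(2+u/\lambda)\left(\tfrac12y^2+\lambda ub^2\right).
\]
Multiplying by $(k-\lambda)/n$ and using the hypothesis shows that the value is nonnegative.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lines}}
Let $\lambda=\ell\sqrt2-1$, so that $\alpha=1/(2\lambda+1)$.

\noindent\underline{The upper bound.}

A graph with eigenvalue $\lambda$ also has the Galois conjugate $-\ell\sqrt2-1$ as an eigenvalue. This is larger than $\lambda$ in absolute value, so by the Perron--Frobenius theorem $\lambda$ is not the largest eigenvalue of the graph. Hence $\kappa(\lambda)=\infty$, and \eqref{eq:JTYZZ} applies.

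\noindent\underline{The lower bound.}

Choose $t$ and $j=0$ as in \S\ref{ssec:proofgraphs}, and let $k$ be the degree in Proposition \ref{prop:G}. Fix an even $h_0\geq4k$ such that Construction \ref{cons:G} is available for all even $h\geq h_0$. Let $c,C$ be the constants of Theorem \ref{thm:X}.

Let $d$ be large, and let $q$ be the largest power of $2$ with $h_0Cq^{4m^2}\leq d$. Then
\[
q^{4m^2}>\frac d{2^{4m^2}h_0C}.
\]
There are irreducible polynomials of every degree over $\F_2$, so there is a place $P$ of norm $q$. Put $X=X_P$ and $M=\mult_X(\theta)$. Theorem \ref{thm:X}(3) gives
\[
h_0|X|\leq d\qquad\text{and}\qquad M\geq c'd^{\beta_m},
\]
where $c'>0$ does not depend on $d$.

Dividing by $2|X|$ with remainder, write
\[
d+M=h|X|+u,\qquad h\text{ even},\quad 0\leq u<2|X|.
\]
Then $h\geq h_0$. The graph $G(P,h)$ has $n=h|X|$ vertices, and its second eigenvalue $\lambda$ has multiplicity $M$. Since $\lambda\geq1$,
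\[
(k-\lambda)(2+u/\lambda)\leq k\,(2+2|X|)\leq4k|X|\leq n.
\]
So Lemma \ref{lem:gram} applies. As $n+u-M=d$, it gives
\[
N_\alpha(d)\geq d+M\geq d+c'd^{\beta_m}.
\]
This proves the theorem. \qed

\end{document}
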